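\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,appendix,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\Hom}{Hom}
\newcommand\wh{\widehat}
\newcommand\ov{\overline}
\newcommand\Z{\mathbb Z}
\newcommand\Ft{\mathbb F_2}
\newcommand\G{\Gamma}
\newcommand\cA{\mathcal A}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cP{\mathcal P}
\newcommand\cW{\mathcal W}
\def\<{\langle}
\def\>{\rangle}

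\begin{document}

\title{Profinite rigidity and automorphisms of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if $\phi\in\Out(F_n)$ acts trivially on $H_1(F_n,\Z/3)$, then every element of $\Out(F_n)$ that is conjugate to $\phi$ in $\Out(\wh F_n)$ is conjugate to $\phi$ in $\Out(F_n)$. Nothing is assumed about growth, irreducibility or periodic conjugacy classes. It follows that an arbitrary outer automorphism of $F_n$ is determined, up to conjugacy and finite ambiguity, by its action on finite quotients. If a free-by-cyclic group has first Betti number $1$ and exponentially growing monodromy, then only finitely many free-by-cyclic groups share its finite quotients, and they are all cyclically commensurable.
\end{abstract}

\section{Introduction}

An automorphism of a finitely generated group acts on each characteristic finite quotient of the group. These actions supply conjugacy invariants that are always available and easy to compute, and one would like to know how close they come to being complete. In the language of mapping tori, one is asking whether the profinite completion of $F\rtimes_\phi\Z$ remembers the monodromy $\phi$.

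Bridson, Reid and Wilton \cite{BRW} showed that it does when $F$ is free of rank $2$. Their proof uses two special properties of $\Out(F_2)$, omnipotence and the congruence subgroup property. They explained that analogues of these properties would recover the monodromy up to a common power for larger fibres, and asked whether the analogues hold. For surfaces there has since been much progress by other means. Liu proved that mapping classes \cite{Liu1} and finite-volume hyperbolic $3$-manifolds \cite{Liu2} are determined up to finite ambiguity, and the removal of that ambiguity for $3$-manifolds is the subject of recent preprints of Xu \cite{Xu} and Hou \cite{Hou}, which we shall not use. For free groups, Hughes and Kudlinska \cite{HK} obtained finite ambiguity among mapping tori with irreducible monodromy and first Betti number $1$.

There are limits to what can be true: Nyberg-Brodda \cite{NB} has shown that free-by-cyclic groups are not always distinguished from one another by their profinite completions. The reducible case also presents a difficulty with no counterpart for surfaces. The strata of an automorphism can be attached to one another along arbitrary words, so numerical invariants such as stretch factors leave infinitely many possibilities.

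In this paper we treat all automorphisms of all finitely generated free groups. Let $\IA_n(3)$ be the kernel of $\Out(F_n)\to\GL(n,\Z/3)$.

\begin{letterthm}\label{A}
Let $\phi\in\IA_n(3)$ and $\psi\in\Out(F_n)$. If $\phi$ and $\psi$ are conjugate in $\Out(\wh F_n)$, then they are conjugate in $\Out(F_n)$.
\end{letterthm}

Thus, if $\psi$ is not conjugate to $\phi$, there is a characteristic subgroup $K$ of finite index in $F_n$ such that their images in $\Out(F_n/K)$ are not conjugate. In particular, the conjugacy class of each element of $\IA_n(3)$ is closed in the congruence topology of $\Out(F_n)$. Some hypothesis on $\phi$ is necessary (see Section \ref{s:last}), but without one we still have the following.

\begin{lettercor}\label{B}
Let $k=|\GL(n,\Z/3)|$. If $\phi,\psi\in\Out(F_n)$ are conjugate in $\Out(\wh F_n)$, then $\phi^k$ and $\psi^k$ are conjugate in $\Out(F_n)$. Each conjugacy class of $\Out(\wh F_n)$ contains only finitely many conjugacy classes of $\Out(F_n)$.
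\end{lettercor}

The first assertion is immediate. For the second, it is enough to know that the $p$-th roots of any $\eta\in\Out(F_n)$ fall into finitely many conjugacy classes when $p$ is prime. Let $C$ be the centralizer of $\eta$. Andrew, Guerch, Horbez and Wade \cite{AGHW} proved that the fibre-preserving outer automorphism group of $F_n\rtimes_\eta\Z$ is of type VF, and it contains $C/\<\eta\>$ with index at most $2$. So $C/\<\eta\>$ has finitely many conjugacy classes of elements of order $p$ \cite[IX.13.2]{Brown}. Each coset of $\<\eta\>$ contains finitely many $p$-th roots of $\eta$, and the corollary follows.

Our last result gives the conclusion of \cite[Theorem 2.4]{BRW} for free groups with no omnipotence hypothesis.

\begin{letterthm}\label{C}
Let $\phi\in\Out(F_n)$ be exponentially growing and suppose that $G=F_n\rtimes_\phi\Z$ has $b_1(G)=1$. If $G'=F_m\rtimes_\psi\Z$ and $\wh G\cong\wh{G'}$, then $m=n$ and $\phi^k$ is conjugate to $\psi^{\pm k}$. There are only finitely many such groups $G'$ up to isomorphism.
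\end{letterthm}

Theorem \ref{A} is proved by induction on rank. An isomorphism of completions can be far from discrete, so the inductive statement is an approximation theorem for certain systems of equations (Section \ref{s:systems}). Two rigidity phenomena drive the induction. An isomorphism of free profinite groups that respects a rigid family of words is discrete up to conjugacy (Section \ref{s:free}). And an isomorphism of completed mapping tori is discrete on the subgroup generated by the periodic orbits of a suitable exponential stratum; this comes from small cancellation theory (Section \ref{s:EG}).

We borrow several ideas. The detection of periodic orbits by twisted Lefschetz numbers comes from \cite{Liu1,HK}. Filling the vertex groups of a free splitting is a technique of \cite{DHKT}. Induction through canonical splittings of a mapping torus with marked subgroups appears in \cite{DT,AGHW}. Our treatment of words builds on work of Cashen--Macura \cite{CM} and Wilton \cite{W1,W2}.

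We assume familiarity with profinite trees \cite{Ribes} and with relative train tracks and CTs \cite{FH}. A bar denotes closure in a profinite completion. We regard a free factor system as a conjugation-invariant set of subgroups. A \emph{Grushko tree} for it is a minimal tree with trivial edge stabilizers and with these subgroups as its non-trivial vertex stabilizers. The \emph{support} of a family of subgroups is the smallest free factor system that carries them.

\section{Approximating profinite solutions}\label{s:systems}

A \emph{fibred group} is a group $G$ with a homomorphism $\chi:G\to\Z$, the \emph{height}, whose kernel $F$ is finitely generated and free. We allow $\chi=0$, and we write $G_k=\chi^{-1}(k\Z)$. \emph{Isomorphisms between fibred groups, or between their completions, are required to preserve height.} Throughout, $\Phi:\wh G\to\wh{G'}$ is such an isomorphism and $\theta:\wh F\to\wh{F'}$ is its restriction. We call $\Phi$ \emph{discrete} if $\Phi(G)=G'$.

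By M.~Hall's theorem, fibred subgroups of $G$ are separable and inherit their full profinite topology. We also use the following facts.
\begin{itemize}
\item[(S1)] Let $A,B\le F$ be finitely generated. Then $\ov A\cap\ov B=\ov{A\cap B}$. If $g\in\wh F$ and $\ov A\cap g\ov Bg^{-1}\ne1$, then $g\in\ov AF\ov B$. (See \cite{WiZ,Ribes}.)
\item[(S2)] $G$ is conjugacy separable \cite{DHKT}. So are its finite-index subgroups, and hence $C_{\wh G}(g)=\ov{C_G(g)}$ for $g\in G$ \cite[Proposition 3.2]{Min}. It follows that $C_{\wh F}(g)=\ov{C_F(g)}$.
\end{itemize}

\subsection{Systems}

\begin{definition}
A \emph{system} for $(G,G')$ has as unknowns an isomorphism $\Theta:G\to G'$, finitely many elements $x_i\in G'$ and finitely many integers. It consists of finitely many \emph{plain equations}
\[ \Theta(g)x_j=x_ig'\qquad(g\in G,\ g'\in G') \]
and \emph{twist equations} $x_j=x_ia'^{\,l}$, where $1\neq a'\in G'$. Each twist equation has its own integer unknown $l$, and must be accompanied by plain equations $\Theta(a)x_i=x_ia'$ and $\Theta(a)x_j=x_ja'$ for some $a\in G$. The \emph{parameters} of a solution are the numbers $\chi(x_i)$ and $l$.

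A \emph{profinite solution} is defined in the same way, with unknowns in $\wh G$, $\wh{G'}$ and $\wh\Z$. It is \emph{approximable} if its parameter vector is a limit of parameter vectors of solutions.
\end{definition}

In particular, a system with an approximable profinite solution has a solution. Join $x_i$ to $x_j$ for each plain equation, and call the components of the resulting graph \emph{blocks}. Reading the coefficients around loops at $x_i$ gives a finitely generated \emph{loop group} $H_i\le G$, and equations $\Theta(h)=x_ih'x_i^{-1}$ for $h\in H_i$, with $h'\in G'$.

\begin{lemma}\label{l:linear}
Suppose that the parameters of finitely many approximable profinite solutions, together with some further elements of $\wh\Z$, satisfy a set of linear equations over $\Z$. Then the approximations can be chosen to satisfy those equations.
\end{lemma}

\begin{proof}
A solution defines an equivariant bijection $(g,i)\mapsto(\Theta(g)x_i,i)$. These can be inverted and composed, and parameters add. So the parameter vectors of the solutions of a system form a coset of a subgroup of $\Z^N$. By Smith normal form, the integer solutions of a linear system over $\Z$ are dense in its $\wh\Z$-solutions.
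\end{proof}

\begin{lemma}\label{l:abelian}
Suppose that $G$ is abelian. A profinite solution is approximable if $\theta(F)=F'$, or if $\Phi$ sends some element of height $1$ into $G'$.
\end{lemma}

\begin{proof}
Write $F=\<c\>$ and $\theta(c)=c'^\lambda$. If $F=1$ or $\lambda=\pm1$, then the system is linear in the remaining unknowns. Otherwise $\lambda m\notin\Z$ for all non-zero integers $m$. Take $s$ of height $1$ with $s'=\Phi(s)\in G'$, and use the bases $(c,s)$ and $(c',s')$. Every twist equation involves a power of $s'$, so the $c'$-coordinates do not interact with the parameters. The $c$-coordinates and the $c'$-coordinates of the coefficients sum to zero around every cycle of equations. We can therefore replace $\lambda$ by $1$ without changing the parameters.
\end{proof}

\subsection{Gluing}

Let $G$ act cocompactly and without inversions on a connected simplicial graph $K$, with fibred stabilizers. Replacing each orbit $G/P$ by $\wh G/\ov P$ gives a profinite graph $\wh K\supseteq K$. A \emph{component} of $\wh K$ will mean a component of the underlying abstract graph, and $Z_0$ denotes the one containing $K$. Call $h\in G$ \emph{loxodromic} if it fixes no vertex of $K$.

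\begin{definition}
We call $K$ a \emph{frame} if it has trivial edge stabilizers or is a tree with abelian edge stabilizers, and the following hold.
\begin{itemize}
\item[(K1)] An embedded finite path in $\wh K$ with both ends in $K$ lies in $K$.
\item[(K2)] The components preserved by a loxodromic $h$ are the $h^\nu Z_0$ with $\nu\in\wh\Z$, and $h^\nu Z_0=Z_0$ only if $\nu\in\Z$. A non-cyclic subgroup whose non-trivial elements are loxodromic preserves only $Z_0$.
\end{itemize}
A \emph{matching} of frames is a $\Phi$-equivariant isomorphism $\sigma:\wh K\to\wh{K'}$ with the following properties.
\begin{itemize}
\item[(M1)] The induced isomorphisms of edge groups are discrete.
\item[(M2)] If $1\ne h\in G$ is elliptic, $h'\in G'$ and $\Phi(h)=xh'x^{-1}$, then $\sigma(p)=xp'$ for some vertices $p\in K$ and $p'\in K'$ fixed by $h$ and $h'$ respectively.
\end{itemize}
\end{definition}

By (K1), each vertex of $Z_0\smallsetminus K$ is joined to $K$ through a unique vertex of $K$. So the vertices of $Z_0$ that a loxodromic element moves least lie in $K$, and such an element fixes no vertex of $\wh K$.

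An acylindrical tree with abelian edge stabilizers is a frame. Here (K1) is the uniqueness of geodesics. The closure $L_h$ of the axis of $h$ is a copy of the Cayley graph of $\wh\Z$. It is the unique minimal $h$-invariant profinite subtree, and its proper subtrees are finite \cite{Ribes}. If $[q,hq]$ is finite then $\ov{\<h\>}[q,hq]\supseteq L_h$, which gives the first part of (K2). If $h_1$ and $h_2$ both preserve a component other than $Z_0$, then uniqueness of geodesics shows that $L_{h_1}\smallsetminus L_{h_2}$ is finite, hence empty. So they have the same axis, and acylindricity gives the second part.

\begin{proposition}\label{p:glue}
Given a profinite solution $(\Phi,x_i,l)$ of a system and a matching $\sigma$, there are systems for the pairs of vertex groups $(G_v,G'_v)$, with profinite solutions whose isomorphisms $\Phi_v$ are induced by $\Phi$, such that if these are approximable then so is the given solution.
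\end{proposition}

\begin{proof}
\emph{Step 1: anchors.} Blocks with trivial loop group impose no constraint and can be discarded. By duplicating unknowns, we arrange that each $x_i$ occurs in at most one twist equation. An \emph{anchor} for $x_i$ is a pair of vertices $p_i\in K$, $p_i'\in K'$ with $\sigma(p_i)=x_ip_i'$. Plain equations transport an anchor to the other unknowns of a block.

If $H_i$ contains a non-trivial elliptic element, (M2) provides an anchor. Otherwise take $1\ne h\in H_i$ and a vertex $p\in K$ that $h$ moves least. Then $x_i^{-1}\sigma(p)=h'^\nu p'$ with $p'\in K'$, by (K2), and we can take $\nu=0$ unless $H_i$ is cyclic. In the cyclic case, choose $h$ to be a power of every element $a$ in the twist equations that meet the block. Replacing $x_i$ by $x_ih'$, and adjusting the rest of the block, takes solutions to solutions and adds a constant vector to the parameters. So we may replace $x_i$ by $x_ih'^\nu$, and again we have an anchor.

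Consider a twist equation $x_j=x_ia'^{\,l}$. If $a$ is loxodromic, then $p_i'$ and $a'^{\,l}p_j'$ lie in one component, so $l\in\Z$. We fix this value and regard the equation as plain. If $a$ is elliptic, we give both $x_i$ and $x_j$ the anchor that (M2) provides for $a$.

\emph{Step 2: local data.} Use $\sigma$ to identify the graphs underlying the two quotient graphs of groups. Choose lifts $\tilde v,\tilde v'$ of each vertex $v$, and write $\iota_e,\iota_e'$ for the edge maps. A word $\gamma=g_0e_1g_1\cdots e_mg_m$ in the path groupoid, from $v$ to $w$, has a value $|\gamma|\in G$ and traces a path from $\tilde v$ to $|\gamma|\tilde w$. Choose $z_v\in\wh{G'}$ with $\sigma(\tilde v)=z_v\tilde v'$, and put $\Phi_v=z_v^{-1}\Phi(\cdot)z_v$ and $n_v=\chi(z_v)$. For edges $e$ from $v$ to $w$ there are $y_e\in\wh{G'_v}$ such that $z_v^{-1}\Phi(|e|)z_w=y_e|e|'y_{\bar e}^{-1}$ and
\begin{equation}\label{e:edge}
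\Phi_v(\iota_ea)\,y_e=y_e\,\iota_e'(\Phi_ea)\qquad(a\in G_e).
\end{equation}
By (M1), $\Phi_e=\Phi_{\bar e}$ is discrete, so these are plain equations. Taking heights gives
\begin{equation}\label{e:height}
\chi(|e|)+n_w-n_v=\chi(y_e)+\chi(|e|')-\chi(y_{\bar e}).
\end{equation}
If $p_i=u\tilde v$ and $p_i'=u'\tilde v'$, we replace $x_i$ by $z_v^{-1}\Phi(u)^{-1}x_iu'\in\wh{G'_v}$. This changes its height by $-n_v$ plus a constant. The remaining twist equations now lie in vertex groups.

\emph{Step 3: paths.} Write the coefficient $g$ of a plain equation as a word $\gamma$ that traces an embedded path. Because of the anchors, $\sigma$ takes this path, after translation, to a path with ends in $K'$. By (K1) the whole path lies in $K'$, so it is traced by a word $g_0'e_1\cdots e_mg_m'$ with value $g'$. Comparing the two words edge by edge gives $c_r\in\wh{G'_{e_r}}$ such that
\begin{equation}\label{e:path}
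u_r=y_{e_r}\iota'_{e_r}(c_r),\qquad \bar u_r=y_{\bar e_r}\iota'_{\bar e_r}(c_r),\qquad \Phi_{v_r}(g_r)\,u_{r+1}=\bar u_r\,g_r',
\end{equation}
where $\bar u_0=x_i$ and $u_{m+1}=x_j$. Conversely, these equations imply the plain equation, by telescoping. After a basis of each edge group is chosen, the first two equations in \eqref{e:path} become chains of twist equations whose exponents are required to agree.

If $K$ is not a tree, then $G$ is the quotient of the fundamental group of its graph of groups by finitely many circuits, since it is finitely presented. Each circuit says that an edge $e$ has the same value as a word $\gamma$ tracing an embedded path. We treat $\gamma$ as above, with $y_e,y_{\bar e}$ in place of $x_i,x_j$.

\emph{Step 4: reassembly.} We now have a system at each vertex, together with linear equations among the parameters and the $n_v\in\ov{\chi(G')}$. Approximate them by Lemma \ref{l:linear}. By \eqref{e:edge}, the resulting $\Theta_v$ and $y_e$ define an isomorphism of path groupoids with $e\mapsto y_eey_{\bar e}^{-1}$. It respects the circuits, so on values it has the form $z_v^{-1}\Theta(\cdot)z_w$ for an epimorphism $\Theta:G\to G'$ and elements $z_v\in G'$. As $G$ is residually finite and $\wh G\cong\wh{G'}$, this is an isomorphism. By \eqref{e:height} it preserves height and we can take $\chi(z_v)=n_v$. Undoing the substitutions gives the required solutions.
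\end{proof}

\subsection{Essential elements}

Suppose that $\chi$ is onto, and represent the monodromy $\phi$ by a map $f$ of a finite graph. The elements $s$ of height $k>0$ act on the universal cover as the lifts of $f^k$. We call $s$ \emph{essential} if its fixed point class has non-zero index; this does not depend on the finite complex used \cite{Jiang}. The following facts are standard.
\begin{itemize}
\item[(E1)] There is a finite set $\Sigma$ of elements of height $1$ such that every essential element is conjugate to a positive word in $\Sigma$. (Follow the orbit of a fixed point.)
\item[(E2)] Let $G$ act on a tree, $F$-cocompactly and with fibred stabilizers. Then essential elements are elliptic, and an element that fixes just one vertex $v$ has the same index in $G$ as in $G_v$. (Compute in a graph of spaces.)
\item[(E3)] Principal lifts of a rotationless power of $\phi$ are essential, by the index inequality of \cite{ZZ}. Every element with $\phi$-periodic conjugacy class commutes with one of them \cite[Lemma 3.30]{FH}.
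\end{itemize}

\begin{lemma}\label{l:essential}
$\Phi$ sends essential elements to conjugates of essential elements.
\end{lemma}

\begin{proof}
Let $s$ be essential, of height $k$. By (S2), every sufficiently large finite quotient $Q$ separates the finitely many $G$-conjugacy classes of essential elements of height $k$. Fixed point classes that are conjugate in $G$ have equal index, so the total index over the $Q$-class of $s$ is non-zero. By the twisted Lefschetz formula \cite{Jiang}, these totals are determined by the traces of an element of height $k$ on $H_*(F,V)=H_*(\wh F,V)$, where $V$ runs over the representations of $Q$ over finite fields of large characteristic. Hence one of the finitely many essential classes of height $k$ in $G'$ has the same image in $Q$. Now use compactness.
\end{proof}

We take our relative train tracks from \cite[Theorem 2.19]{FH}. They realize any given chain of invariant free factor systems, and their indivisible periodic Nielsen paths end at vertices. Fix a lift $e$ of an edge in an exponentially growing (EG) stratum. Let $P$ be the semigroup of elements $p$ of positive height such that the tightened path $pe$ contains $e$ in its interior, and let $H=\<P\>$. We call $H$ the \emph{group of the stratum}.

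It is an image of the fundamental group of the transition graph, so it is finitely generated. Each $p\in P$ has an expanding fixed point inside $e$, which ends no Nielsen path and so is its only fixed point. Hence \emph{every element of $P$ is essential}. Also \emph{$P$ is dense in $\ov H$}, because a closed subsemigroup of a compact group is a subgroup. Finally, \emph{some element of $H\cap F$ has an axis that crosses $e$}. Indeed, if $g_1e$ and $g_2e$, with $g_i\in F$, are coherently oriented interior edges of some $se$, then $g_1^{-1}g_2=(g_1^{-1}s)(g_2^{-1}s)^{-1}$ is such an element.

\section{Free groups}\label{s:free}

\begin{theorem}\label{t:free}
If $\chi=0$, then every profinite solution is approximable. The same holds if $G$ and $G'$ have non-abelian fibres and trivial monodromy.
\end{theorem}

The second assertion follows from the first and Lemma \ref{l:linear}, since a system for $F\times\Z$ consists of a system for $F$ and some linear equations.

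A \emph{line} of $F$ is a maximal cyclic subgroup, which we identify with its axis in a Cayley tree. A \emph{pair} $(F,\cW)$ consists of a non-abelian $F$ and a set of lines forming finitely many orbits. For a clopen set $U\subset\partial F$, let $\delta U$ be the finite set of lines of $\cW$ with exactly one end in $U$. The pair is \emph{one-ended} if $\cW$ has support $\{F\}$; equivalently, $\delta U\neq\emptyset$ whenever $U\ne\emptyset,\partial F$. It is \emph{rigid} if the space obtained from $\partial F$ by identifying the ends of each line is connected and has no cut point or cut pair \cite{CM}. In that case $|\delta U|\ge3$ for all such $U$. A finitely generated subgroup inherits the lines that it meets non-trivially.

The purely discrete facts that we need about pairs are proved in the appendix.

\subsection{Free splittings and rigid pairs}

By Shapiro's lemma, a class $J\in H^1(F,\Ft[[\wh F]])$ is a family of classes $J_K\in H^1(K,\Ft)$, indexed by the finite-index subgroups and compatible under corestriction. Evaluating these on the lines of $K$ gives an element $\delta J\in\Ft[[\wh\cW]]$, where $\wh\cW=\varprojlim K\backslash\cW$. It records the restrictions of $J$ to the lines. A clopen set $U$ defines a class in $H^1(F,\Ft[F])$, and its translates by $g\in\wh F$ satisfy $\delta(gU)=g\,\delta U$.

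\begin{lemma}\label{l:inj}
If $(F,\cW)$ is one-ended and $\delta J=0$, then $J=0$.
\end{lemma}

\begin{proof}
Regard $z\in H_1(K,\Ft)$ as a $K$-invariant cycle in the Cayley tree. We seek $m:\cW\to\Ft$ with $\sum m(\ell)\ell=z$. A finite set of edges defines a clopen set, by parity. If every line crosses the set an even number of times, then the clopen set is trivial. The edge set is then the coboundary of a finite set of vertices, and $z$ vanishes on it. So the equations are consistent. By Lemma \ref{a:periodic}, they have a solution invariant under a finite-index subgroup $K_1\le K$. The transfer of $z$ to $K_1$ is then a sum of lines, so $J_K(z)=J_{K_1}(\mathrm{tr}\,z)=0$.
\end{proof}

The next lemma is essentially due to Wilton \cite{W2}; see also \cite{JSZ}.

\begin{lemma}\label{l:pull}
Let $\cF'$ be a free factor system of $F'$. The non-trivial subgroups $F\cap\theta^{-1}(g\ov{A'}g^{-1})$, where $A'\in\cF'$ and $g\in\wh{F'}$, form a free factor system $\theta^*\cF'$ of $F$.
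\end{lemma}

\begin{proof}
Let $F$ act through $\theta$ on the completion of a Grushko tree for $\cF'$, with edge set $E$. It suffices to show that each group $A$ in the support of the elliptic elements of $F$ is elliptic. We may assume that $A$ is non-abelian, so it is one-ended relative to finitely many orbits of elliptic lines. The $\Ft$-valued measures of mass $1$ on the vertices form an affine space over $\Ft[[E]]$, which is a product of copies of $\Ft[[\wh A]]$. By Lemma \ref{l:inj}, $A$ fixes a point $y$ of this space. A non-trivial element of $A$ fixes no non-zero vector of $\Ft[[E]]$. So an elliptic line fixes only one point of the affine space, and $y$ is the Dirac mass at its fixed vertex.
\end{proof}

We write $\theta_*$ for $(\theta^{-1})^*$. We say that $\theta$ \emph{matches} two families of subgroups if it takes the conjugates of the closures of the first family onto those of the second. By (S1), if $\theta^*\cF'$ carries $\cF$ and $\theta_*\cF$ carries $\cF'$, then $\theta$ matches $\cF$ with $\cF'$. In particular, \emph{matched families have matched supports}.

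\begin{proposition}\label{p:rigid}
If $(F,\cW)$ is rigid and $\theta$ matches $\cW$ with a set of lines of $F'$, then $\theta$ is conjugate to a discrete isomorphism.
\end{proposition}

\begin{proof}
We first claim that if $\delta J$ has finite support $D$, then $J$ is a finite sum of classes $gV$, with $V$ clopen and $g\in\wh F$. If $D=\emptyset$ this is Lemma \ref{l:inj}. Otherwise let $K\lhd F$ have finite index. Since $J\ne0$, the same lemma shows that $K$ is not one-ended relative to $\cW\smallsetminus\ov KD$. So some non-trivial $U$ has $\delta U\subset\ov KD$. When $K$ is small enough, Lemma \ref{a:sparse} gives a non-trivial $V$, from a finite list of orbits independent of $K$, such that all but at most one line of $\delta V$ lies in $\ov KD$. By compactness, there are $V$ and $g\in\wh F$ such that all but at most one line of $g\,\delta V$ lies in $D$. As $|\delta V|\ge3$, the support of $\delta(J-gV)$ is smaller than $D$. The claim follows by induction.

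Let $F$ act through $\theta$ on the profinite Cayley tree of $F'$, with edge set $E$. The chains $[1,\theta(g)]$ form a cocycle with values in $\Ft[[E]]\cong\Ft[[\wh F]]^n$. Each line of $\cW$ preserves a translate of the closure of an axis, on which its own closure has finitely many orbits. So the claim applies to each coordinate, and the cocycle is cohomologous to one whose values are finite chains. Equivalently, there is a measure $y$ of mass $1$ on the vertices such that $(\theta(g)-1)y$ bounds a finite chain for every $g\in F$.

If $g\ne1$, then $y$ is $g$-invariant, hence zero, outside finitely many $\ov{\<g\>}$-orbits. Using two non-commuting elements, we see that $y$ has finite support. The components on which $y$ has odd mass form a finite, non-empty, $F$-invariant set. The components are the cosets of $F'$, so after conjugating we may assume that a finite-index subgroup of $F$ maps into $F'$ and preserves each of them. By (K2) there is only one, so $\theta(F)\le F'$. A dense finitely generated subgroup of $F'$ is the whole group.
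\end{proof}

\subsection{The JSJ tree}

A one-ended pair has a canonical JSJ tree $S$, which depends only on the set of cyclic splittings in which $\cW$ is elliptic \cite{GL,Cashen}. A subgroup that is elliptic in all of these is \emph{universally elliptic}. The tree is bipartite. Its \emph{cyclic} vertices are stabilized by distinct universally elliptic lines, and its \emph{large} vertices have non-abelian stabilizers. Give a large vertex group the lines that it inherits from $\cW$ and from its neighbours. It is then either rigid or the fundamental group of a compact surface with its boundary. In a surface other than a pair of pants, only peripheral subgroups are universally elliptic. A cyclic vertex of valence $2$ that is not in $\cW$ has a rigid neighbour.

By (S1), the cyclic vertices of $\wh S$ correspond to the centralizers of the non-trivial intersections of distinct large vertex groups, and adjacency is non-trivial intersection. So \emph{if $\theta$ matches the large vertex groups of two such trees, it induces an isomorphism $\wh S\to\wh{S'}$}. A non-trivial elliptic subgroup $C$ has a \emph{centre}: the cyclic vertex that it fixes if there is one, and its unique fixed vertex otherwise. By (S1) again, $\ov C$ has the same centre in $\wh S$.

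\begin{lemma}\label{l:jsj}
If $\theta$ matches the lines of two one-ended pairs, then it matches their large vertex groups.
\end{lemma}

\begin{proof}
Say that a finitely generated $L\le F$ has a \emph{partner} $L'$ if $L'\le F'$ is finitely generated and $\theta(\ov L)$ is conjugate to $\ov{L'}$. By (S1), subgroups with partners are closed under intersection. If $L$ is one-ended relative to lines that have partners, then $L$ has a partner, which is one-ended relative to the partner lines. To see this, pass to a finite-index subgroup in which $L$ is a free factor and compare supports.

By Lemma \ref{a:intersect}, each cyclic vertex group outside $\cW$ has a partner, and a finite-index subgroup of that partner is a finite intersection of one-ended subgroups $L_i'$. The partner is universally elliptic. For if it were hyperbolic in a relative cyclic splitting, then each $L_i'$, and hence their intersection, would meet the stabilizer of an edge on its axis non-trivially. We can therefore add to $\cW$ and $\cW'$ the cyclic vertex groups of both trees, and their partners, without changing the trees.

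Now each large vertex group $F_v$ has a one-ended partner $L'$. Suppose that $L'$ is not elliptic in $S'$. Then it splits over one of its own lines, relative to the others. If $v$ is rigid, Proposition \ref{p:rigid} shows that $L'$ is rigid, which is a contradiction. If $v$ is a surface, take a large vertex of the minimal subtree of $L'$. Its stabilizer in $L'$ is one-ended and of infinite index, and so is its partner in $F_v$. But a surface pair has no one-ended subgroup of infinite index.

Thus $\theta$ maps each large vertex group into one. So does $\theta^{-1}$, and distinct large vertex groups have procyclic intersection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:free}]
The loop groups are matched, so their supports are matched. After multiplying the unknowns by constants, the system breaks up into one system for each conjugacy class in the support. Solutions of these combine to give a solution for $F$, since the complementary free factors have equal rank. Cyclic factors are covered by Lemma \ref{l:abelian}. So we may assume that $F$ is non-abelian and that the loop groups have support $\{F\}$.

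Let $\cW$ consist of the lines of generators of the loop groups and of their pairwise products, together with four non-conjugate lines from each non-cyclic loop group. By Serre's lemma the pair is one-ended and the loop groups are universally elliptic. The non-cyclic ones fix rigid vertices. Lemma \ref{l:jsj} gives $\sigma:\wh S\to\wh{S'}$, and centres give (M2).

Each cyclic vertex group or boundary group is mapped with an exponent $\lambda\in\wh\Z^\times$. We have $\lambda=\pm1$ on $\cW$ and, by Proposition \ref{p:rigid}, next to a rigid vertex. The boundary classes of an orientable surface satisfy exactly one relation in homology, while those of a non-orientable surface are independent. So $\theta$ preserves orientability, and the exponents of an orientable surface are equal once its boundary is oriented coherently. Passing to orientation covers shows that those of any surface agree up to sign. As $S$ is connected, every $\lambda$ is $\pm1$. This proves (M1). It also shows that at each surface vertex there is a homeomorphism, inducing $\Theta_v$ say, that acts on the oriented boundary classes as $\theta_v$ does.

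Apply Proposition \ref{p:glue}, using centres as anchors. Cyclic vertices are covered by Lemma \ref{l:abelian}. At a rigid vertex, Proposition \ref{p:rigid} gives a matching of Cayley trees, and we apply Proposition \ref{p:glue} again, with trivial vertex groups.

Within a block, the anchors either coincide or lie in the star of a rigid vertex. So no path of positive length in Step 3 meets a surface vertex, and all loop groups there are peripheral. Thus each unknown there has the form $\theta_v(g_i)^{-1}x_b\,b'^{\,m_i}g_i'$. Here $b$ is a boundary generator, $x_b$ is a fixed element with $\theta_v(b)=x_bb'x_b^{-1}$, the elements $g_i,g_i'$ are discrete, and $m_i\in\wh\Z$. The equations become linear equations in the $m_i$ and the twist exponents, which involve neither $\theta_v$ nor $x_b$. Approximate their solution by integers and use $\Theta_v$ in place of $\theta_v$.
\end{proof}

\section{Exponentially growing strata}\label{s:EG}

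\subsection{Fillings}

We write \emph{virtually special} for hyperbolic and virtually compact special. Such groups are hereditarily conjugacy separable \cite{MZ}. Double cosets of their quasiconvex subgroups are separable \cite{MinG}, and the closures of an almost malnormal quasiconvex family are almost malnormal \cite{WZ}. Wise's malnormal special quotient theorem (MSQT) \cite{Wise,AGM} says that the members of such a family have finite-index subgroups such that filling along any smaller finite-index normal subgroups gives a virtually special group.

Let $G$ be hyperbolic relative to a finite family $\cP$ of fibred subgroups of non-zero height. We call $(G,\cP)$ \emph{fillable} if there are arbitrarily small finite-index subgroups $N_Q\le Q\cap F$, normal in $Q\in\cP$, for which $G/\<\!\<N_Q\>\!\>$ is virtually special. We call these quotients \emph{fibre fillings}; the height is defined on them. By the MSQT they have further virtually special fillings in which $\cP$ has finite image, and every finite quotient of $G$ factors through one of these \emph{finite fillings}. There are two examples.

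Call $G$ \emph{cusped} if it is the mapping torus of a pseudo-Anosov map of a compact surface with non-empty boundary, and its cusp groups are abelian. Its deep fibre fillings are closed hyperbolic $3$-orbifold groups, so it is fillable by \cite{Agol}.

Call a proper invariant free factor system $\cF$ \emph{peripheral} if it carries every periodic conjugacy class and no non-trivial element of $G$ normalizes two of its members. Dahmani and Li \cite{DL} proved that $G$ is then hyperbolic relative to the normalizers $G_A$ of the groups $A\in\cF$. Deep fibre fillings are hyperbolic \cite{Osin} and virtually free-by-cyclic, so they are virtually special \cite{HW,Agol}.

A \emph{coned graph} is a connected cocompact simplicial $G$-graph $K$, with trivial edge stabilizers, whose vertices are the elements of $G$ and the \emph{cone points} $gQ$ for $Q\in\cP$. It is fine and hyperbolic. Deep fillings $G/N$ satisfy a uniform linear relative isoperimetric inequality \cite{Osin}, which has the following standard consequences.
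\begin{itemize}
\item[(D1)] The graphs $K/N$ are $\delta$-hyperbolic for a uniform $\delta$.
\item[(D2)] Given $L$, in all sufficiently deep fillings every circuit of length at most $L$ is the image of a circuit in $K$.
\item[(D3)] An orbit of a given loxodromic element remains a quasigeodesic, with uniform constants, in all sufficiently deep fillings.
\end{itemize}

\begin{lemma}\label{l:coned}
If $(G,\cP)$ is fillable, then every coned graph $K$ is a frame. Every circuit in $\wh K$ is a translate of a circuit in $K$, and a non-trivial element of $\wh G$ fixes at most one vertex.
\end{lemma}

\begin{proof}
For a finite filling $R=G/N$, the completion of $K/N$ is a disjoint union of copies of $K/N$, indexed by $\wh R/R$. A circuit in $\wh K$ maps to a circuit in one of these copies when the filling is deep. As $K$ has finitely many orbits of circuits of each length, (D2) and compactness give the assertion about circuits. Edge stabilizers are trivial, so a circuit with an edge in $K$ lies in $K$. Comparing a path as in (K1) with a path in $K$ now proves (K1).

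Suppose that $g\ne1$ fixes two cone points. By (S1), $\chi(g)\ne0$. So $g$ has infinite order in the completion of a fibre filling in which the two points remain distinct. This contradicts almost malnormality.

Let $h$ be loxodromic, fix $o\in K$, and suppose that $d(q,hq)<\infty$. In a finite filling, $h$ preserves the copy $g(K/N)$ containing the image of $q$, so $g^{-1}hg\in R$. Hereditary conjugacy separability gives $g\in\ov{C_R(h)}R=\ov{\<h\>}R$. By (D1) and (D3), the image of $q$ is uniformly close to $\ov{\<h\>}o$. By compactness, $q\in\ov{\<h\>}Z_0$. If $h^\nu Z_0=Z_0$, then $h^\nu\in R$ and so $\nu\in\Z$. Finally, if $h^\nu Z_0=h_1^{\nu_1}Z_0$ for independent loxodromics $h$ and $h_1$, then $h_1^{-\nu_1}h^\nu\in R$. Double coset separability and almost malnormality force $\nu\in\Z$.
\end{proof}

\subsection{The main argument}

Let $\G$ be a fibre filling of $G'$. Choose generators of height $0$ or $1$, including the set $\Sigma$ of (E1). Call an element \emph{vertical} if it is conjugate to a positive word in $\Sigma$. Height is $1$-Lipschitz on the Cayley graph, so a vertical element has a geodesic axis and its translation length equals its height. The next lemma is the source of rigidity.

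\begin{lemma}\label{l:key}
Let $\alpha,\beta\in\wh\G$. Suppose that $\alpha$, $\beta$ and all $\alpha^i\beta^j$ with $i,j\geq1$ are conjugate to vertical elements. Then $\alpha$ and $\beta$ are simultaneously conjugate into $\G$. If $\alpha\in\G$, the conjugator can be taken in $\ov{\<\alpha\>}$.
\end{lemma}

\begin{proof}
Write $\alpha=gag^{-1}$ with $a$ vertical, and let $\ell_\alpha\subset\wh\G$ be the $g$-translate of the closure of an axis of $a$. Every point of $\ell_\alpha$ conjugates $\alpha$ into $\G$. Define $\ell_\beta$ similarly. It suffices to find a point of $\ell_\alpha$ at finite distance from $\ell_\beta$. By compactness, it is enough to bound their distance modulo $K$, for each torsion-free normal subgroup $K$ of finite index, by a constant that depends only on $\G$.

Choose vertical elements $a_K,b_K$ that are $\ov K$-conjugate to $\alpha,\beta$, with axes that agree with $\ell_\alpha,\ell_\beta$ modulo $K$. If they have $K$-conjugate powers, then suitable $K$-translates of the axes are parallel and we are done. Otherwise choose $i$ and $j$, large and divisible, such that $r_1=a_K^i$ and $r_2=b_K^j$ lie in $K$ and have the same height $L$. By the MSQT we can assume that the quotients of $K$ by $\<\!\<r_1,r_2\>\!\>$, $\<\!\<r_1,r_2^2\>\!\>$ and $\<\!\<r_1^2,r_2\>\!\>$ are residually finite, and that $r_2$ and $r_1$ survive in the second and third respectively.

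The element $\alpha^i\beta^j$ is $\ov K$-conjugate to a vertical element $w\in K$ of height $2L$. It dies in the completion of the first quotient, so $w\in\<\!\<r_1,r_2\>\!\>$. Now $w$ moves a point $x$ of its axis a distance $2L$. For large $L$, Greendlinger's lemma for hyperbolic groups \cite{Delzant} shows that the displacement of $x$ under a non-trivial element of $\<\!\<r_1,r_2\>\!\>$ can be reduced by at least $0.7L$, by multiplying by a $K$-conjugate of some $r_m^{\pm1}$. So $w$ is a product of at most two such conjugates. By heights there are exactly two, and both are positive. The other two quotients show that one is conjugate to $r_1$ and the other to $r_2$.

If the axes of these two conjugates are a large distance $d$ apart, then their product has translation length at least $2L+2d-C$, where $C$ depends only on the hyperbolicity constant of $\G$. But $w$ has translation length $2L$. So $d$ is bounded independently of $K$.
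\end{proof}

\begin{proposition}\label{p:discrete}
Let $H=\<P\>\le G$ be the group of an EG stratum, and let $(G',\cP')$ be fillable. If $\Phi(a)$ is conjugate to a loxodromic element of $G'$ for some $a\in P$, then $\Phi(H)$ is conjugate into $G'$.
\end{proposition}

\begin{proof}
We suppress $\Phi$, and conjugate so that $a\in G'$. Add the maximal cyclic subgroup containing $a$ to $\cP'$; the result is still fillable. Let $K$ be a coned graph, and let $o$ be the cone point fixed by $a$. By Lemma \ref{l:essential}, each element of $P$ is conjugate to an essential element of $G'$.

We first show that $H$ preserves $Z_0$. If geodesics from $o$ to $x$ and to $a^Jx$ in $K/N$ stay close for a long time, then their first edges lie on a circuit of bounded length. By (D2) and fineness, we can therefore fix $J>0$ and $C$ such that the Gromov product $(x\cdot a^Jx)_o$ is at most $C$ for all $x$, in all deep fibre fillings $\G=G'/N$.

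Let $b\in P$. By Lemma \ref{l:key}, an element of $\ov{\<a\>}$ conjugates the image of $b$ to some $b_N\in\G$. For $j=1$ or $j=1+J$ we have $(b_N^{-1}o\cdot a^jb_No)_o\le C+\delta$. For that $j$, the translation length of $a^jb_N$ on $K/N$ is at least $d(o,b_No)$ minus a uniform constant. On the other hand, by conjugacy separability, $a^jb_N$ is conjugate in $\G$ to the image of an element of $G'$ that does not depend on $N$. So $d(o,b_No)\le D$ for some $D$ independent of $N$. By compactness, $d(o,bo)\le D$ in $\wh K$.

Each edge and each circuit of $Z_0$ lies in exactly one translate of $K$. So the incidence graph of these translates and the cone points of $Z_0$ is a tree $Y$, on which $H$ acts. We claim that each $b\in P$ is elliptic in $Y$. Write $b=gb'g^{-1}$ with $b'\in G'$. If $b'$ is loxodromic, then $g^{-1}Z_0=b'^\nu Z_0$ by (K2), and $b$ preserves $gb'^\nu K\subset Z_0$. If $b'$ is parabolic, then $b_N$ is elliptic, so $d(o,b_N^{2i}o)\le d(o,b_N^io)+2\delta$ for all $i$. Hence $d(o,b^{2^r}o)\le D+2\delta r$ in $\wh K$, and $b$ cannot be hyperbolic in $Y$.

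Since $P$ is closed under products, Serre's lemma shows that $H$ fixes a vertex of $Y$. This vertex is not a cone point, because $a$ fixes only $o$, whose stabilizer is procyclic, and $H\cap F\ne1$. So $H$ preserves a translate of $K$, and the stabilizer of $K$ is $G'$.
\end{proof}

\subsection{The top stratum}

Let $\cF$ be a maximal proper invariant free factor system, and take a relative train track realizing it. Suppose that the top stratum is EG, with group $H$. Collapsing the lower strata gives a Grushko tree $T$ for $\cF$. For $X\subset G\smallsetminus1$, let $K(X)$ be the graph on $G\sqcup\cF$ in which $g$ is joined to $gx$ for each $x\in X$, and to $gAg^{-1}$ whenever $X$ meets $A\in\cF$.

\begin{lemma}\label{l:top}
There is a finite set $X\subset H\smallsetminus1$ such that $K(X)$ is connected. If $G$ is cusped, then $H=G$.
\end{lemma}

\begin{proof}
Label an edge $e_1$ of $T$ by the coset $gH$ if $\chi(g)>0$ and $ge\supset e_1$. This is well defined: if also $g_1e\supset e_1$, choose $u$ such that $ue_1$ contains $e$ in its interior, and then $ug,ug_1\in P$. Every edge has a label and every coset occurs. A \emph{piece} is a maximal subtree with constant label. Each generic leaf of the stratum lies in a piece.

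Blow up each vertex $v$ that lies in several pieces to a star, with one new edge for each piece at $v$. The leaves cross no new edge. If a new edge had trivial stabilizer in $F$, it would define a non-trivial free splitting whose vertex groups carry both $\cF$ and the leaves. But the smallest free factor system carrying these is invariant, so it is $\{F\}$ by maximality.

Therefore, if a piece labelled $gH$ contains a vertex $v$ that lies in a second piece or has $F_v\ne1$, then $gHg^{-1}\cap F_v\ne1$. Hence $K(H\smallsetminus1)$ is connected. A finite subset suffices, since $G$ is finitely generated and $\cF$ has finitely many orbits.

If $G$ is cusped, then $\cF$ consists of boundary subgroups, so the stabilizer of a piece is finitely generated. It carries a leaf of a minimal filling lamination, so it has finite index in $F$. As $T$ is minimal, there is only one piece, and hence only one coset.
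\end{proof}

\begin{lemma}\label{l:cusped}
If $G$ and $G'$ are cusped, then $\Phi$ is conjugate to a discrete isomorphism and every profinite solution is approximable.
\end{lemma}

\begin{proof}
The semigroup $P$ is dense in $\wh G$, and the conjugates of the closed cusp groups form a proper closed subset of $\wh{G'}$. So Proposition \ref{p:discrete} applies, and after conjugating we have $\Phi(G)\le G'$. Then $\theta(F)$ is finitely generated and dense in $F'$, so $\Phi$ is discrete. It gives a matching of coned graphs, and we apply Proposition \ref{p:glue} and Lemma \ref{l:abelian}.
\end{proof}

\section{Profinite rigidity for automorphisms}

\begin{theorem}\label{t:main}
Let $G$ and $G'$ be the mapping tori of $\phi,\psi\in\IA_n(3)$, where $n\ge2$. Then every profinite solution of a system for $(G,G')$ is approximable.
\end{theorem}

Theorem \ref{A} is the case of the empty system. Indeed, a conjugacy in $\Out(\wh F_n)$ forces $\psi\in\IA_n(3)$ and gives an isomorphism $\Phi$, while an isomorphism $G\to G'$ restricts to a conjugacy in $\Out(F_n)$. The single equation $\Theta(t)x=xt'$, for stable letters $t$ and $t'$, gives the corresponding theorem for $\Aut(F_n)$.

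We argue by induction on $n$. Handel and Mosher proved that an element of $\IA_n(3)$ fixes every periodic conjugacy class of elements or of free factors \cite[Part II, Theorems 3.1 and 4.1]{HM}. Its restriction to an invariant free factor again acts trivially on homology mod $3$.

By (E3), (S2) and Lemma \ref{l:essential}, $\theta$ sends each periodic class into a conjugate of some $\ov{C_{F'}(s')}$ with $\chi(s')\ne0$. This has the following consequence.
\begin{equation}\label{e:per}
\text{If $\cF'$ carries all periodic classes, then so does $\theta^*\cF'$.}
\end{equation}
In particular, the periodic classes fill $F$ if and only if they fill $F'$.

\subsection{The case where periodic classes fill}\label{ss:fill}

The periodic classes are carried by finitely many fixed subgroups of principal lifts. Let $\cW$ consist of the lines of their generators and of the pairwise products of these, and let $S$ be the JSJ tree. It is canonical, so $G$ acts on it. Every subgroup $C_F(s)$ with $\chi(s)\ne0$ is universally elliptic. Periodic classes are fixed, so the stabilizers in $G$ of cyclic vertices and of edges are isomorphic to $\Z^2$.

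At a surface vertex other than a pair of pants, only peripheral classes are periodic, so $G_v$ is cusped. At any other large vertex, the pair has finite outer automorphism group \cite{CM}, so every class in $F_v$ is periodic, hence fixed. An element of $F_v$ that fixes no edge therefore commutes with an element of height $1$, which must lie in $G_v$. So the monodromy of $G_v$ has finite order and is trivial on homology. Thus $G_v=F_v\times\<s_v\>$ with $\chi(s_v)=1$, and $F_v=C_F(s_v)$. We call $v$ a \emph{product vertex}.

The elements $s_v$ are essential \cite{ZZ}, so $\theta$ matches the product vertex groups, by Lemma \ref{l:essential} and (S2). Let $v$ be cusped. The elements of its semigroup $P$ have unique fixed points, so they commute with no boundary element and fix only $v$. By (E2) they are essential in $G$, so their images are elliptic in $\wh{S'}$. By Lemma \ref{l:top}, every element of $\Phi(\ov{G_v})$ is elliptic.

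This group has a fixed vertex. Indeed, let $U$ be an open normal subgroup of $\wh{G'}$, and let $U_0$ be the closed subgroup generated by its elliptic elements. Then $U/U_0$ is torsion-free, so the image of $\Phi(\ov{G_v})$ modulo $U_0$ is finite and fixes a vertex of the profinite tree $U_0\backslash\wh{S'}$. Now let $U$ shrink. By symmetry, $\theta$ matches all the large vertex groups, and we obtain $\sigma:\wh S\to\wh{S'}$. It is $\Phi$-equivariant, because vertices are determined by their stabilizers in $\wh F$.

To check (M1), consider a cyclic vertex $c$; it has finite valence. If it has a cusped neighbour, then Lemma \ref{l:cusped} shows that $\Phi_c$ sends a finite-index subgroup of $G_c$ into $G'_c$. Otherwise the same is true of the subgroup generated by the distinct elements $s_v,s_w$ of two neighbours. In either case $\Phi_c$ is discrete.

For (M2), let $h\ne1$ be elliptic. If $C_F(h)\ne1$, take the centre of this elliptic subgroup and use (S2). Otherwise $h$ fixes no edge of $\wh S$, because edge stabilizers are abelian and meet $\wh F$ non-trivially, and we take its unique fixed vertex. Similarly, $S$ is acylindrical, since $C_F(h)$ contains the $F$-stabilizer of every edge fixed by $h$.

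Proposition \ref{p:glue} now reduces the theorem to Lemma \ref{l:abelian}, Theorem \ref{t:free} and Lemma \ref{l:cusped}.

\subsection{Invariant free splittings}\label{ss:tame}

Call a proper free factor system \emph{tame} if it carries all periodic classes and the action of $F$ on one of its Grushko trees extends to some $G_k$. After replacing $k$ by a multiple, each edge stabilizer is generated by an element $s$ of height $k$. The fixed subtree of $s$ is its \emph{cylinder}. It is bounded, since the elliptic group $C_F(s)$ acts cocompactly on it. Distinct cylinders can meet only at vertices with non-trivial stabilizer in $F$.

\begin{lemma}\label{l:tame}
If $\cA'$ is tame, then so is $\cA=\theta^*\cA'$.
\end{lemma}

\begin{proof}
The system $\cA$ is proper and invariant, and it carries the periodic classes by \eqref{e:per}. Choose $k$ such that $\phi^k$ is rotationless and $G'_k$ acts on a Grushko tree $S'$ for $\cA'$. Let $G_k$ act on $\wh{S'}$ through $\Phi$. Its essential elements are elliptic, by (E2) and Lemma \ref{l:essential}.

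Take a CT $f$ for $\phi^k$ in which a filtration element $\Delta$ realizes $\cA$ \cite[Theorem 4.28]{FH}. By density, every element of the group of an EG stratum is elliptic. So there is no EG stratum above $\Delta$, and each higher edge satisfies $f(E)=E\cdot u$. If every $u$ is trivial or lies in $\Delta$, then collapsing $\Delta$ shows that $\cA$ is tame.

Otherwise, let $E$ be the lowest exception. Take the component of the lower filtration element that contains $u$, and collapse the lifts of $\Delta$ in its universal cover. This gives a tree $S_1$ on which the mapping torus of that component acts. A lift $s$ that fixes the initial direction of a lift of $E$ is principal, so it fixes a vertex $o$ of $\wh{S'}$. It is hyperbolic in $S_1$, because $u\cdot f_\#(u)\cdots$ is a reduced ray.

Let $v_i$, for $i\in\Z$, be the successive vertices at which the axis of $s$ changes cylinder, with $sv_i=v_{i+m}$. Let $s_i$ be the element of height $k$ that fixes $[v_{i-1},v_i]$. The $s_i$ are distinct. The $F$-stabilizers of the $v_i$ are distinct members of $\cA$, so they fix distinct vertices $w_i$ of $\wh{S'}$. Let $\gamma_i\ne0$ be the $\Ft$-chain with boundary $w_i-w_{i-1}$. It is supported on the closed set $D_i$ of edges fixed by $s_i$. If $\gamma$ has boundary $w_0-o$, then $\gamma_1+\dots+\gamma_m=(s-1)\gamma$. So this sum vanishes modulo $\ov{\<s\>}$.

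We get a contradiction by showing that $D_1\sqcup\dots\sqcup D_m$ injects in that quotient. An edge stabilizer has only one element of height $k$. So if $s^\nu D_i$ meets $D_j$, then $s^\nu s_is^{-\nu}=s_j$. In $\wh S_1$, the element $s_j$ then fixes the geodesic from $v_j$ to $s^\nu v_i$. If $\nu\notin\Z$, this geodesic contains the whole axis, which is impossible. So $\nu\in\Z$ and $i+m\nu=j$, whence $i=j$ and $\nu=0$.
\end{proof}

Suppose now that a tame system exists, on either side. Choose a minimal tame system $\cA'$ and let $\cA=\theta^*\cA'$. Then $\theta_*\cA$ is tame and is carried by $\cA'$, so it equals $\cA'$. Thus $\theta$ matches $\cA$ with $\cA'$.

Let $S_0$ be a $G_k$-tree for $\cA$ as above. Enlarge $k$, on both sides, so that each edge generator $s$ has the same centralizer in $F$ as all its powers. Then distinct edge generators are not commensurable. Let $S_c$ be the bipartite graph whose vertices are the members of $\cA$ and the elements of height $k$ that normalize at least two members, with adjacency given by normalizing. This is the tree of cylinders of $S_0$ \cite{GL}, and $G$ acts on it by conjugation.

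By (S2), the edges of $\wh S_0$ fixed by an edge generator $s$ are the $\ov{C_F(s)}$-translates of its fixed edges in $S_0$. An element of $\wh G$ of height $k$ that fixes two vertices fixes an edge, so it is conjugate to an edge generator. Hence $\wh S_c$ has the same description in terms of $\wh G$ and the conjugates of the closures of the members of $\cA$. So $\Phi$ induces an isomorphism $\wh S_c\to\wh{S_c'}$.

Whenever $C_F(s)\ne1$, collapse the edge from $s$ to the member of $\cA$ that contains $C_F(s)$. These are exactly the edges with non-trivial stabilizer in $F$. We obtain Grushko trees $S$ and $S'$, on which $G$ and $G'$ act, and an isomorphism $\sigma:\wh S\to\wh{S'}$. The monodromy fixes the vertices of $F\backslash S$ with non-trivial group and is trivial on homology mod $3$, so it acts trivially on this graph. Every edge stabilizer is therefore generated by an element of height $1$, and (M1) holds.

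Orient each edge towards the element $s$ that defines it. All the edges fixed by an element $h\ne1$ of $G$ have the same terminal vertex. By (S2) this remains true in $\wh S$. That vertex, or the unique fixed vertex if $h$ fixes no edge, gives (M2), and we also see that $S$ is acylindrical. Apply Proposition \ref{p:glue}. Vertex groups with non-abelian fibre are covered by induction. The others are covered by Lemma \ref{l:abelian}, since they contain edge groups.

\subsection{End of the proof: the irreducible case}\label{ss:irr}

\begin{lemma}\label{l:periph}
If $\cF$ is peripheral, then $\cF'=\theta_*\cF$ is peripheral and $\theta$ matches $\cF$ with $\cF'$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{e:per} and the last statement of Lemma \ref{l:coned}. For the second, we show by induction on rank that each invariant free factor $A$ carried by $\cF$ is carried by $\theta^*\cF'$. If every class in $A$ is periodic, this is \eqref{e:per}. Otherwise let $\cG$ be a maximal proper invariant free factor system of $A$. By induction, $\theta^*\cF'$ carries $\cG$. By maximality, it suffices to show that it carries one further element of $A$. Take a relative train track for $\phi$ that realizes $\cG$ and $A$, and consider the stratum at which $A$ appears.

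If this stratum is not EG, then collapsing the lower ones gives a $G_A$-tree with infinite cyclic edge stabilizers. Two members of $\cG$ whose vertices are as close as possible are normalized by a common non-trivial element. By Lemma \ref{l:coned}, they fix the same cone point in the completed coned graph of $G'$. So $\theta^*\cF'$ carries the group that they generate.

If the stratum is EG, with group $H=\<P\>$, take $h\in H\cap F$ whose axis crosses it. Then $h$ is carried by $A$ but not by $\cG$. If every element of $\Phi(P)$ fixes a cone point, then so does $\theta(h)$, by density. Otherwise Proposition \ref{p:discrete} shows that $\theta(h)$ is conjugate to an element of $F'$, and that element is carried by $\cF'$ by definition. In both cases $\theta^*\cF'$ carries $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We may assume that the periodic classes do not fill and that there is no tame system. Let $\cF$ be a maximal proper invariant free factor system carrying the periodic classes. The top stratum above $\cF$ is EG, since otherwise $\cF$ would be tame.

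We check that $\cF$ is peripheral. An attracting lamination $\Lambda$ of the top stratum is not geometric, since a geometric stratum would give a periodic class outside $\cF$. So the classes not attracted to $\Lambda$ are those carried by a proper invariant free factor system \cite[Part III, \S1]{HM}, which equals $\cF$ by maximality. Suppose that $s\ne1$ normalizes distinct $A,B\in\cF$. A product $ab$ of non-trivial elements of $A$ and $B$ is not carried by $\cF$. But its translation length in a Grushko tree is constant under iteration of $s$, so it is not attracted to $\Lambda$. This is a contradiction.

By Lemma \ref{l:periph}, $\Phi$ matches the normalizers of the members of $\cF$ with those of a peripheral system $\cF'$. Let $H=\<P\>$ be the group of the top stratum. It contains a loxodromic element, so by density some element of $P$ fixes no cone point, and neither does its image. By Proposition \ref{p:discrete}, we may conjugate so that $\Phi(H)\le G'$. Take $X$ as in Lemma \ref{l:top}, and put $K=K(X)$ and $K'=K(\Phi X)$. Then $\Phi$ induces an isomorphism $\sigma:\wh K\to\wh{K'}$.

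We must show that $K'$ is connected. Choose a connected $F$-cocompact subgraph $K_0\subset K$ that contains all group elements of height $0$ or $1$. Since $\Phi$ preserves height, $\sigma(\ov{K_0})$ is the closure of an $F'$-cocompact subgraph $K_0'\subset K'$. The quotients of $K_0'$ by finite-index subgroups of $F'$ are connected. So the stabilizer in $F'$ of a component of $K_0'$ is dense. It is also finitely generated, so it equals $F'$. Thus $K_0'$ is connected, and hence so is $K'$.

By Lemma \ref{l:coned}, $K$ and $K'$ are frames and $\sigma$ is a matching. Apply Proposition \ref{p:glue}. The groups $G_A$ with $A$ non-abelian are covered by induction. If $A$ is cyclic, then a conjugate of $A$ meets $X$. So the induced isomorphism $\wh A\to\wh{A'}$ is discrete, and Lemma \ref{l:abelian} applies.
\end{proof}

\section{Mapping tori, torsion and omnipotence}\label{s:last}

\begin{proof}[Proof of Theorem \ref{C}]
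Since $b_1=1$, the isomorphism takes $\wh F_n$ to $\wh F_m$. So $m=n$, and $\phi$ is conjugate to $\psi^\mu$ in $\Out(\wh F_n)$ for some $\mu\in\wh\Z^\times$. By Corollary \ref{B}, it suffices to show that $\mu=\pm1$. (For $3$-manifolds, compare \cite{Hanany}.)

We claim that a power of $\phi$ has an eigenvalue off the unit circle on the homology of a finite-index subgroup. Hadari \cite{Hadari} proved this for fully irreducible automorphisms and for pseudo-Anosov maps of orientable surfaces with boundary. The property passes to $\phi$ from invariant quotients and, by M.~Hall's theorem, from finitely generated invariant subgroups. Pass to a power in $\IA_n(3)$, and to a minimal invariant free factor on which it grows exponentially. The case of \S\ref{ss:tame} cannot occur, by minimality. In the case of \S\ref{ss:fill} there is a cusped vertex, and we use an orientable cover of its fibre. In the case of \S\ref{ss:irr}, a fibre filling is virtually the mapping torus of an atoroidal automorphism, which has a power that is fully irreducible on some free factor. This proves the claim.

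After passing to powers, we obtain invertible integer matrices $M$ and $M'$ such that $M$ is conjugate to $M'^\mu$ over $\wh\Z$. An eigenvalue $\alpha\ne1$ of $M$ and the eigenvalues $\beta_i$ of $M'$ generate a torsion-free group $\Lambda$ in a number field $L$. Modulo each prime of $L$ we have $\alpha\equiv\beta_i^\mu$ for some $i$. By Kummer theory, the Galois group of the field of all roots of $\Lambda$, over the maximal cyclotomic extension of $L$, is an open subgroup $O\le\Hom(\Lambda,\wh\Z)$. Chebotarev's theorem, applied to power residue symbols, shows that each $\xi\in O$ satisfies $\xi(\alpha)=\mu\xi(\beta_i)$ for some $i$. One of these finitely many closed subgroups of $O$ must be open. So $\alpha=\beta_i^\mu$ in $\Lambda\otimes\wh\Z$. Hence $\mu$ is rational, and $\mu=\pm1$.
\end{proof}

Theorem \ref{A} fails for some elements of finite order. Let $V=(\Z/5\times\<u\>)*\Z/25$. For $j=1,2$, define $\pi_j:V\to\Z/25$ by the standard inclusions on the finite groups and by $\pi_j(u)=j$. The kernels are free of rank $25$, and a preimage of $1$ defines $\phi_j\in\Out(F_{25})$. If $\lambda\in\wh\Z^\times$ is congruent to $2$ mod $25$, then the automorphism $u\mapsto u^\lambda$ of $\wh V$ shows that $\phi_1$ and $\phi_2$ are conjugate in $\Out(\wh F_{25})$. A conjugacy in $\Out(F_{25})$ would give an automorphism of $V$ relating $\pi_1$ to $\pi_2$. But every automorphism preserves $\Z/5\times\<u\>$ up to conjugacy, and so preserves $\pm\pi_j(u)$ mod $5$.

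This example does not show that the conjugator can be taken in the closure of $\Out(F_{25})$, and we do not settle the following question.

\begin{question}
Is $\Out(F_n)$ conjugacy separable?
\end{question}

Our methods do not decide whether pseudo-Anosov or fully irreducible elements are congruence omnipotent, as asked in \cite[\S5]{BRW}. They do reach automorphisms for which omnipotence is false. If $\alpha\in\Aut(F_3)$ is atoroidal and fully irreducible, then $\alpha*\alpha^2$, $\alpha*\alpha^3$ and $\alpha^2*\alpha^5$ define hyperbolic elements of $\Out(F_6)$. Their stretch factors show that they are independent. The first two commute and the third is their product, so its order in any finite quotient divides the least common multiple of theirs.

\begin{question}
Can the hypotheses on $b_1$ and on growth be removed from the finiteness statement in Theorem \ref{C}?
\end{question}

\begin{appendices}
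\section{Appendix: Cuts in line patterns}

The first lemma is a linear version of M.~Hall's theorem, in the spirit of \cite{RR}.

\begin{lemma}\label{a:periodic}
Consider an $F$-invariant system of affine equations over $\Ft$, each involving finitely many unknowns, with finitely many orbits of unknowns and of equations. Suppose that the unknowns have finitely generated stabilizers. Then the solutions with finite $F$-orbit are dense in the space $X$ of all solutions.
\end{lemma}

\begin{proof}
By duplicating unknowns and equating the copies, we may assume that they are indexed by $F\times\{1,\dots,r\}$. Let $B\subset F$ be a ball that contains a translate of each equation, and let $X_B$ be the set of restrictions of solutions to $B$. For each generator $a$, the spaces $X_B$ and $X_{aB}=aX_B$ have the same size and map affinely onto $X_{B\cap aB}$. So there is a permutation $\pi_a$ of $X_B$ such that $a\pi_a(u)$ agrees with $u$ on $B\cap aB$. These permutations define a right action of $F$ on $X_B$. For $u\in X_B$, the patterns $g(u\cdot g)$ agree on overlaps, because balls in a tree are convex. They form a solution with finite orbit that extends $u$.
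\end{proof}

In the next three lemmas $(F,\cW)$ is rigid. We use a basis for which the Whitehead graph is connected and has no cut vertex. Let $\omega$ bound the length of the overlap of two distinct lines. A \emph{half-space} is a side of an edge of the Cayley tree, and we identify it with its set of ends.

Fix a clopen set $U$, and colour the points of $\partial F$ according to whether they lie in $U$. A half-space is \emph{mixed} if it contains both colours. By considering the Whitehead graph at the root of a minimal mixed half-space, we see that every mixed half-space contains a line of $\delta U$. A segment is \emph{clear} if each line of $\delta U$ contains it or projects to one of its endpoints.

\begin{lemma}\label{a:clear}
There is a constant $m$, independent of $U$, with the following property. Let $Y$ be a half-space at the middle edge of a clear segment of length at least $m$. Then for $V=Y\cap U$ or $V=Y\smallsetminus U$, the set $\delta V$ consists of the lines of $\delta U$ contained in $Y$ and at most one more line.
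\end{lemma}

\begin{proof}
The branches that leave a clear segment at interior vertices are not mixed, and no line joins two of different colours. We claim that, for large $m$, those within distance $\omega+1$ of the middle edge all have one colour. If not, a limit of longer and longer counterexamples is a bi-infinite geodesic whose branches have both colours, with no line joining different colours. Its ends give a cut point or a cut pair, contrary to rigidity.

Let $V$ be the part of $Y$ of the other colour. A line that has an end in $V$ and leaves $Y$ follows the segment for the $\omega+1$ edges before the middle. There is at most one such line.
\end{proof}

\begin{lemma}\label{a:sparse}
For each $N$ there are finitely many orbits of non-trivial clopen sets with the following property. Let $K$ be a sufficiently small finite-index subgroup, and let $U$ be non-trivial with $\delta U$ contained in $N$ orbits of $K$. Then, for some $V$ in the list, all but at most one line of $\delta V$ lies in $\delta U$.

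In particular, every sufficiently small $K$ remains one-ended when any one $K$-orbit of lines is deleted.
\end{lemma}

\begin{proof}
Let $R=(2N+1)m$. Double cosets of cyclic subgroups are separable, so we may assume that distinct lines in a $K$-orbit are more than $4R$ apart. Take a mixed half-space as far as possible from a base vertex, and pointing away from it. If its depth is at most $R$, put $V=U$.

Otherwise go back $R$ steps, to a half-space $Y_0$. Every line of $\delta U$ that meets $Y_0$ passes within $R+1$ of its root, so there are at most $N$ such lines. The segment of length $R$ therefore contains a clear segment of length $m$. Apply Lemma \ref{a:clear} to its far side. The resulting $V$ is non-trivial and is determined by a ball of radius $R+1$, so it lies in one of finitely many orbits. When $N=1$ we get $|\delta V|\le2$, which is impossible.
\end{proof}

\begin{lemma}\label{a:avoid}
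Let $c\in\cW$, and let $\eta\in\partial F$ be a point that is not an end of $c$. Every sufficiently small finite-index subgroup $K$ has a non-abelian one-ended free factor $L$ that contains $K\cap c$ and satisfies $\eta\notin\partial L$.
\end{lemma}

\begin{proof}
Let $Y\ni\eta$ be a half-space far from $c$; note that $|\delta Y|$ is bounded independently of $Y$. There is no $U$ with $c\in\delta U\subset\{c\}\cup\delta Y$. For otherwise there would be a long clear segment between $c$ and $Y$, and Lemma \ref{a:clear} would give $V$ with $c\in\delta V$ and $|\delta V|\le2$.

By linear algebra, there is therefore a set $Z\subset\cW$ that contains $c$, misses $\delta Y$ and covers each edge an even number of times. By Lemma \ref{a:periodic}, we may assume that $Z$ is $K$-invariant. Let $L$ be the member of the support of $Z$ in $K$ that contains $K\cap c$. If $L$ were cyclic, some clopen $U$ would have $\delta U\cap Z=\{c\}$, contradicting evenness. Since $L$ is one-ended relative to $Z$ and $Z$ misses $\delta Y$, the set $\partial L$ misses $Y$.
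\end{proof}

The pruning in our last proof follows Wilton \cite{W1}.

\begin{lemma}\label{a:intersect}
Let $(F,\cW)$ be one-ended, and let $c\notin\cW$ be a cyclic vertex of its JSJ tree $S$. Then some finite-index subgroup of $c$ is an intersection of finitely many finitely generated subgroups that are one-ended relative to $\cW$.
\end{lemma}

\begin{proof}
For each $\xi\in\partial F\smallsetminus\partial c$, we shall find a one-ended $L$ with $L\cap c\ne1$ and $\xi\notin\partial L$. This suffices, because $c$ acts cocompactly on $\partial F\smallsetminus\partial c$ and each $L$ has finitely many conjugates under $c$.

Choose a finite-index subgroup $K$ whose rigid vertex groups are small enough for the last assertion of Lemma \ref{a:sparse} and for Lemma \ref{a:avoid}, and such that cyclic vertices have the same valence in $K\backslash S$ as in $S$. By passing to a cover of the graph $K\backslash S$, which leaves the vertex groups unchanged, we arrange that it has girth greater than $12$. Let $u$ be the neighbour of $c$ in the direction of $\xi$. We modify the graph of groups in one of two ways.

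Suppose that $u$ is rigid, $c$ has valence $2$, and its other neighbour is a surface. Let $\eta=\xi$ if $\xi\in\partial F_u$. Otherwise let $\eta$ be an end of the edge group at $u$ in the direction of $\xi$. Replace $K_u$ by the free factor given by Lemma \ref{a:avoid}, and delete the edges at $u$ that this factor does not carry. In every other case, simply delete the edge from $c$ to $u$.

Now repeatedly delete any surface vertex that has lost an edge, and any cyclic vertex outside $\cW$ that has fewer than two edges left. A cyclic vertex of valence $2$ outside $\cW$ has a rigid neighbour, so this process stops within distance $5$ of $u$. By the girth condition, no rigid vertex other than the modified one loses more than one edge, and some remaining vertex group contains $K\cap c$. Let $L$ be the fundamental group of its component.

Every large vertex group of $L$ is one-ended relative to its edges and $\cW$, by Lemma \ref{a:sparse}. Every cyclic vertex lies in $\cW$ or has valence at least $2$. So $L$ is one-ended relative to $\cW$ \cite[Theorem 18]{W1}. By construction, $\xi\notin\partial L$.
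\end{proof}
\end{appendices}

\end{document}
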